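\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Existence and uniqueness of minimal mass blowup solutions to the mass critical half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the mass critical half-wave equation
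\[
iu_t=Du-|u|^{2/d}u,\qquad x\in\R^d.
\]
First, for every $d\ge1$ we construct a minimal mass blowup solution with any prescribed positive energy and any momentum. We then prove that, up to symmetries, these are the only minimal mass solutions that blow up in finite time if $d=1$, and the only radial ones if $d\ge2$. Without symmetry, we obtain a lower bound on the blowup speed with the sharp constant, and we show that the constructed solutions are the only ones that attain it.
\end{abstract}

\section{Introduction}
This paper is concerned with the focusing half-wave equation in dimension $d\ge1$,
\begin{equation}\label{hw}
\begin{cases}
i\partial_tu=Du-|u|^{2/d}u,\\
u(t_0,x)=u_0(x),\quad u:I\times\R^d\to\mathbb C,
\end{cases}
\end{equation}
where $D$ is the Fourier multiplier $|\xi|$. Equations of this type describe continuum limits of lattices with long-range interactions \cite{KLS} and serve as models of wave turbulence \cite{MMT}. We write
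\[
p=1+\tfrac2d,\qquad f(u)=|u|^{p-1}u,\qquad F(u)=\tfrac1{p+1}|u|^{p+1},\qquad (g,h)=\Re\int g\bar h .
\]

We begin with the structure of the equation. It reads $i\partial_tu=E'(u)$, and its conserved quantities are
\begin{align*}
\text{Mass}\quad M(u)&=\|u\|_2^2,\\
\text{Momentum}\quad P(u)&=(iu,\nabla u),\\
\text{Energy}\quad E(u)&=\tfrac12\|D^{1/2}u\|_2^2-\int F(u).
\end{align*}
It is invariant under phase rotations, space-time translations and the scaling $u\mapsto\lambda^{-d/2}u(t/\lambda,x/\lambda)$. The scaling preserves the mass, and its generator is $\Lambda=\frac d2+x\cdot\nabla$.

We do not rely on a Cauchy theory in the energy space. For a real vector field $\bh$ put $\Lambda_\bh=\bh\cdot\nabla+\frac12\dv\bh$. By a \emph{solution} we mean a function $u\in C(I;H^{1/2})$ that satisfies \eqref{hw} in $H^{-1/2}$, has constant energy, and obeys the local momentum law
\begin{equation}\label{locmom}
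\frac{d}{dt}\,\frac12(iu,\Lambda_\bh u)=\frac12([D,\Lambda_\bh]u,u)-\frac1d\int\dv\bh\,F(u)
\end{equation}
whenever $\bh$ and all its derivatives are bounded. Mass and momentum are then conserved. The energy and momentum laws follow from the equation by the usual regularization if $u\in C(I;H^1)$ or $f(u)\in L^1_{loc}(I;H^{1/2})$. For $d=2$ this includes $C(I;H^s)$ with $s>\frac34$, the well-posedness class of \cite{HW}. For $d=1$ both laws are automatic, see Remark \ref{rem1d}.

Let $Q$ be the positive radial ground state of $DQ+Q=Q^p$, and let
\[
L_+=D+1-pQ^{p-1},\qquad L_-=D+1-Q^{p-1},\qquad Lg=L_+\Re g+iL_-\Im g .
\]
We use the following results of Frank, Lenzmann and Silvestre \cite{FL,FLS}. The function $Q$ is smooth, lies in $H^1$ and satisfies $Q\sim\langle x\rangle^{-d-1}$. One has $\ker L_+=\operatorname{span}\{\partial_jQ\}$, $L_-\ge0$ and $\ker L_-=\R Q$. The sharp Gagliardo--Nirenberg inequality reads
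\begin{equation}\label{GN}
E(u)\ge\tfrac12\|D^{1/2}u\|_2^2\Big(1-\big(\|u\|_2/\|Q\|_2\big)^{2/d}\Big),
\end{equation}
and its optimizers are the complex multiples of translates and dilates of $Q$. By \eqref{GN}, the $H^{1/2}$ norm of a solution can blow up only if $\|u\|_2\ge\|Q\|_2$.

Define $S_0,S_1,\dots,S_d\perp Q$ by $L_-S_0=\Lambda Q$ and $L_-S_j=-\partial_jQ$, and introduce the positive constants
\[
e_1=\tfrac12(L_-S_0,S_0),\qquad p_1=2(L_-S_1,S_1),\qquad C_*=2\sqrt{e_1}\,\|D^{1/2}Q\|_2 .
\]
We address two questions about blowup at the minimal mass.

\medskip
1) \textbf{Existence of minimal mass blowup solutions.}
Equation \eqref{hw} has no pseudo-conformal symmetry to provide such solutions explicitly. Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed them for $d=1$. Georgiev and Li treated $d=2$ in \cite{GL1}, whose published version concerns radial solutions, and in \cite{GL3}, which gives nonradial solutions in $H^s$, $\frac34<s<1$. They treated the radial case for $d=3$ in \cite{GL2}. As $d$ grows, the low regularity of $f$ becomes an obstacle. Our first result covers every dimension and every momentum.

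\begin{thm}[Existence]\label{thm1}
Let $d\ge1$, $E_0>0$, $P_0\in\R^d$, and let $k>\frac d2+1$ be an integer. There exist $t^*=t^*(d,k,E_0,P_0)<0$ and a solution $u^*=u^*_{E_0,P_0}\in C([t^*,0);H^k(\R^d))$ of \eqref{hw} with
\[
\|u^*\|_2=\|Q\|_2,\qquad E(u^*)=E_0,\qquad P(u^*)=P_0 .
\]
With $\lambda^*=E_0/(4e_1)$, it satisfies, uniformly in $x\in\R^d$,
\begin{equation}\label{asym}
u^*(t,x)=\big(1+\cO(|t|)\big)\frac{e^{i/(\lambda^*|t|)}}{(\lambda^*t^2)^{d/2}}\,Q\Big(\frac{x}{\lambda^*t^2}\Big).
\end{equation}
Moreover $|t|\,\|D^{1/2}u^*(t)\|_2\to C_*/\sqrt{E_0}$ as $t\to0^-$.
\end{thm}

The speed $|t|^{-1}$ agrees with \cite{KLR,GL3}. The exponent $-2$ printed in the preprint version of \cite{GL1} is that of the squared norm.

\medskip
2) \textbf{Uniqueness of minimal mass blowup solutions.}
For the mass critical Schr\"odinger equation, uniqueness is a theorem of Merle \cite{M93}. Rapha\"el and Szeftel \cite{RS} extended it to an inhomogeneous equation without pseudo-conformal symmetry. For \eqref{hw} with $d=1$, several regimes above the minimal mass are now known: multi-bubble solutions \cite{CSZ}, Bourgain--Wang solutions \cite{KKP1}, and negative energy blowup with a log-log upper bound \cite{Park,KKP2}. Uniqueness at the minimal mass is listed as open in \cite{GL1} and again in \cite{KKP2}, and we know of no earlier result on it in any dimension. The next theorem is our main result.

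\begin{thm}[Uniqueness]\label{thm2}
Let $d\ge1$ and let $u$ be a solution of \eqref{hw} on $[t_0,T)$, $T<\infty$, with
\[
\|u\|_2=\|Q\|_2,\qquad \limsup_{t\to T^-}\|D^{1/2}u(t)\|_2=\infty .
\]
Put $E_0=E(u)$ and $P_0=P(u)$. Then $E_0>0$, there is $x_0\in\R^d$ such that $|u(t)|^2\rightharpoonup\|Q\|_2^2\,\delta_{x_0}$ as $t\to T^-$, and
\begin{equation}\label{rate}
\liminf_{t\to T^-}\,(T-t)\|D^{1/2}u(t)\|_2\ge C_*/\sqrt{E_0}.
\end{equation}
Assume in addition \emph{one} of the following:
\begin{itemize}
\item[(a)] $d=1$;
\item[(b)] $d\ge2$ and $u$ is radial;
\item[(c)] $(T-t)^{d/2}\|u(t)\|_{L^\infty(|x-x_0|\ge c(T-t))}\to0$ as $t\to T^-$, for every $c>0$;
\item[(d)] equality holds in \eqref{rate}.
\end{itemize}
Then there is $\gamma_0\in\R$ such that, wherever both sides are defined,
\[
u(t,x)=e^{i\gamma_0}u^*_{E_0,P_0}(t-T,x-x_0).
\]
\end{thm}

The classification is therefore complete in one dimension, and for radial solutions in all dimensions. The solution $u^*$ satisfies (c) and (d). By Theorem \ref{thm2} and \eqref{asym}, it does not depend on $k$, and it is radial if $P_0=0$. For nonradial solutions with $d\ge2$, each of (c) and (d) is thus equivalent to the conclusion. We do not prove that they always hold.

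The profile ansatz and the mixed energy/virial functional come from \cite{RS,KLR}, and the overall plan of the classification is that of \cite{RS}. We expand the profile to infinite order, as was done in \cite{KKP2} for a different, almost self-similar profile. The construction uses the backward compactness scheme of \cite{M90}. As in \cite{CN}, a pointwise lower bound on the solution compensates for the roughness of $f$. Two solutions are compared through their relative energy, as in \cite{Str}.

The main new step is to show that no energy remains outside the bubble at the blowup time. In \cite{RS} this uses dispersive smoothing of the Schr\"odinger flow, which \eqref{hw} lacks. We combine a virial estimate at the scale $T-t$ with a bound on the energy flux towards infinite frequency. The latter is modelled on the commutator estimates for Onsager's conjecture \cite{CET,CCFS}.

The paper proceeds as follows. Section 2 builds the profile. Section 3 decomposes an arbitrary minimal mass blowup solution. Section 4 contains the virial estimates, and Section 5 shows that the exterior energy vanishes. Section 6 propagates smallness backwards in time. Section 7 proves both theorems. Auxiliary estimates are in the appendices.

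\medskip\noindent\textbf{Notations}\\
- $\|\cdot\|_r$ is the $L^r$ norm and $\|g\|_{H^{1/2}}^2=\|D^{1/2}g\|_2^2+\|g\|_2^2$.\\
- Implicit constants may depend on $d,k,E_0,P_0$, and $C$ may change from line to line. $\cO(h^\infty)$ means $\cO(h^N)$ for every $N$.\\
- For $v,w\in\mathbb C$ we set $v\cdot w=\Re(v\bar w)$ and
\[
N_w(v)=f(w+v)-f(w)-f'(w)v,\qquad G_w(v)=F(w+v)-F(w)-f(w)\cdot v .
\]
- $\chi$ is smooth, radial and nonincreasing, with $\chi=1$ for $|y|\le1$ and $\chi=0$ for $|y|\ge2$. We put $\bw(y)=\frac y{|y|}\int_0^{|y|}\chi^2(r)\,dr$.\\
- $\sigma=\min\{\frac12,\frac1d\}$ and $S=(S_1,\dots,S_d)$.\\
- $\rho$ is the radial solution of $L_+\rho=S_0$. From $L_+\Lambda Q=-Q$ and symmetry we get, for $1\le j,l\le d$,
\begin{equation}\label{pair}
\begin{gathered}
(S_0,\Lambda Q)=-(Q,\rho)=2e_1,\qquad (S_j,\partial_lQ)=-\tfrac{p_1}2\delta_{jl},\\
(S_j,\Lambda Q)=(S_0,\partial_lQ)=0 .
\end{gathered}
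\end{equation}

\section{Approximate Blowup Profile}
Let $\cY$ be the Fr\'echet space of smooth functions with $|\nabla^ng(y)|\lesssim_n\langle y\rangle^{-d-1-n}$ for all $n$. By Lemma \ref{decay}, it contains $Q$, $S_j$ and $\rho$, and it is preserved by $D$, $\Lambda$ and $L_\pm^{-1}$. Every $g\in\cY$ satisfies $|g|\lesssim Q$. Hence $q\mapsto f(q)=Q^pf(q/Q)$ is a smooth map from a neighbourhood of $Q$ in $\cY$ into $\cY$.

For time-dependent parameters $\lambda>0$, $\alpha\in\R^d$, $\gamma\in\R$ we write
\[
\cT g(x)=\frac{e^{i\gamma}}{\lambda^{d/2}}\,g\Big(\frac{x-\alpha}\lambda\Big),\qquad \frac{ds}{dt}=\frac1\lambda .
\]
Then $u=\cT v$ satisfies \eqref{hw} if and only if
\begin{equation}\label{renorm}
iv_s=E'(v)+\gamma_sv+i\frac{\lambda_s}\lambda\Lambda v+i\frac{\alpha_s}\lambda\cdot\nabla v .
\end{equation}
We seek $v=Q_\cP$, where $\cP=(a,b)\in\R\times\R^d$, under the laws $\lambda_s/\lambda=-a$, $\alpha_s/\lambda=b$, $\gamma_s=1$ and $\cP_s=X(\cP)$. The vector field $X=(X^a,X^b)$ is one of the unknowns. We abbreviate $q=Q_\cP$.

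\begin{lemma}[Profile of infinite order]\label{profile}
Near $\cP=0$ there are smooth maps $\cP\mapsto q\in\cY$ and $\cP\mapsto X\in\R^{1+d}$ such that
\[
q=Q+i(aS_0+b\cdot S)+\cO(|\cP|^2),\qquad \|q\|_2=\|Q\|_2,
\]
and such that the smooth $\cY$-valued map
\begin{equation}\label{Phi}
\Phi_\cP:=E'(q)+q-ia\Lambda q+ib\cdot\nabla q-iX\cdot\partial_\cP q
\end{equation}
vanishes to infinite order at $0$. The Taylor coefficients of $q$ are real in even degree and imaginary in odd degree. Those of $X$ vanish in degree $0$ and in odd degree.
\end{lemma}

\begin{proof}
\textbf{Step 1. Formal series.} We construct $q=\sum Q_n$ and $X=\sum_{n\ge2}X_n$, where $Q_n$ and $X_n$ are homogeneous polynomials of degree $n$ in $\cP$. Take $Q_0=Q$ and $Q_1=i(aS_0+b\cdot S)$. Let $n\ge2$, and suppose that the sums up to degree $n-1$ have the stated parities and satisfy
\[
\Phi_\cP=-R_n+\cO(|\cP|^{n+1}),\qquad \|q\|_2^2=\|Q\|_2^2+\cO(|\cP|^n),
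\]
with $R_n$ homogeneous of degree $n$. This holds for $n=2$. The parities give $\Phi_{-\cP}=\overline{\Phi_\cP}$, so $R_n$ is real for even $n$ and imaginary for odd $n$. We must solve
\begin{equation}\label{order}
LQ_n+X_n^aS_0+X_n^b\cdot S=R_n
\end{equation}
and cancel the term of degree $n$ in the mass.

Let $n$ be even. By \eqref{pair}, a unique $X^b_n$ makes $R_n-X_n^b\cdot S$ orthogonal to $\nabla Q$. Then \eqref{order} has a real solution for every $X_n^a$, and
\[
(Q,Q_n)=-(\Lambda Q,L_+Q_n)=2e_1X_n^a-(\Lambda Q,R_n).
\]
The term of degree $n$ in the mass is $2(Q,Q_n)$ plus a known polynomial. We choose $X_n^a$ to cancel it.

Let $n$ be odd. Any $q$ and $X$ satisfy $(\Phi_\cP,iq)=-\frac12X\cdot\partial_\cP\|q\|_2^2$. For the sums up to degree $n-1$, the right side is $\cO(|\cP|^{n+1})$. Hence $(R_n,iQ)=0$, and \eqref{order} has an imaginary solution with $X_n=0$. The mass is even in $\cP$, so it has no term of degree $n$.

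\textbf{Step 2. Summation.} Borel's lemma, which holds for maps into a Fr\'echet space, gives smooth $q$ and $X$ with these Taylor series. Finally we multiply $q$ by $\|Q\|_2/\|q\|_2=1+\cO(|\cP|^\infty)$.
\end{proof}

\begin{lemma}\label{EP}
The functions $e(\cP)=E(q)$, $\pi(\cP)=P(q)$ and $X$ satisfy
\begin{gather}
e=e_1a^2+\tfrac{p_1}4|b|^2+\cO(|\cP|^4),\qquad \pi=p_1b+\cO(|\cP|^3),\label{eexp}\\
X\cdot\partial_\cP e=-ae+\cO(|\cP|^\infty),\label{eflow}\\
X^a=-\tfrac12a^2+\tfrac{p_1}{8e_1}|b|^2+\cO(|\cP|^4),\qquad X^b=-ab+\cO(|\cP|^4).\label{Xexp}
\end{gather}
\end{lemma}

\begin{proof}
The Taylor series of $e$ is even and that of $\pi$ is odd. The mass of $q$ is constant, $E(Q)=0$, and $Q$ is a critical point of $E+\frac12M$. Hence the leading terms are $\frac12(LQ_1,Q_1)$ and $2(iQ_1,\nabla Q)$, which gives \eqref{eexp}. Pairing \eqref{Phi} with $iE'(q)$ and using $(E'(q),\Lambda q)=E(q)$ gives \eqref{eflow}. Pairing it with $2\nabla q$ gives $X\cdot\partial_\cP\pi=-a\pi+\cO(|\cP|^\infty)$. The lowest order terms of these two identities yield \eqref{Xexp}.
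\end{proof}

For arbitrary $C^1$ parameters $(\lambda,\alpha,\gamma,\cP)$ we define
\begin{gather*}
m_\lambda=\frac{\lambda_s}\lambda+a,\quad m_\alpha=\frac{\alpha_s}\lambda-b,\quad m_\gamma=\gamma_s-1,\quad m_\cP=(m_a,m_b)=\cP_s-X,\\
\Theta=m_\gamma q+im_\lambda\Lambda q+im_\alpha\cdot\nabla q-im_\cP\cdot\partial_\cP q+\Phi_\cP .
\end{gather*}
The computation behind \eqref{renorm} gives
\begin{equation}\label{resid}
i\partial_t(\cT q)-E'(\cT q)=-\lambda^{-1}\cT\Theta .
\end{equation}
We also set $\cZ=\{\Lambda q,\ \partial_jq,\ \partial_aq,\ \partial_{b_j}q:\ 1\le j\le d\}$.

We now solve $m_\lambda=m_\alpha=m_\cP=m_\gamma=0$. Introduce
\[
\Gamma=(\mu,\beta,\nu,\alpha),\qquad \mu=\sqrt\lambda,\quad\beta=a/\sqrt\lambda,\quad\nu=b/\lambda .
\]
The equations become $\gamma_t=\mu^{-2}$ and
\begin{equation}\label{ode}
\mu_t=-\frac\beta2,\qquad \beta_t=\frac{X^a+a^2/2}{\mu^3},\qquad \nu_t=\frac{X^b+ab}{\mu^4},\qquad \alpha_t=\mu^2\nu .
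\end{equation}
By \eqref{Xexp}, both numerators are $\mu^4$ times smooth functions of $\Gamma$. Thus \eqref{ode} is smooth across $\mu=0$, and $\beta_t=\cO(\mu)$.

Given $E_0>0$ and $P_0$, let $\Gamma^*$ be the solution with
\[
\Gamma^*(0)=(0,\beta_0,\nu_0,0),\qquad \beta_0=\sqrt{E_0/e_1},\qquad\nu_0=P_0/p_1 .
\]
Then $\mu=-\frac12\beta_0t+\cO(t^3)$, so $\mu^{-2}-(\lambda^*t^2)^{-1}$ is smooth in $(t,\beta_0,\nu_0)$. We define the phase $\gamma^*$ as $1/(\lambda^*|t|)$ plus the primitive of this function that vanishes at $0$. For small $t<0$ these parameters satisfy
\begin{equation}\label{laws}
\lambda=\lambda^*t^2+\cO(t^4),\quad \alpha=\cO(|t|^3),\quad \gamma^*=\frac1{\lambda^*|t|}+\cO(|t|),\quad |\cP|\lesssim|t| .
\end{equation}
We denote by $W$ the function $\cT q$ with these parameters. Its error $\psi_W=i\partial_tW-E'(W)=-\lambda^{-1}\cT\Phi_\cP$ is $\cO(|t|^\infty)\langle x\rangle^{-d-1}$, and so are all derivatives of $\psi_W$.

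\begin{lemma}\label{modes}
There are functions $Z_1(t),\dots,Z_{2d+3}(t)$ with $|Z_l|\lesssim|t|^{-C}|W|$ and
\[
\|i\partial_tZ_l-DZ_l+f'(W)Z_l\|_2=\cO(|t|^\infty),
\]
such that every $\cT Z$ with $Z\in\cZ\cup\{iq\}$ is a real linear combination of them with coefficients $\cO(|t|^{-C})$.
\end{lemma}

\begin{proof}
Let $Z_l$ be the derivatives of $e^{i\gamma_0}W(t-T,x-x_0)$ with respect to $\theta=(T,\beta_0,\nu_0,x_0,\gamma_0)$, taken at $T=0$, $x_0=0$, $\gamma_0=0$. Differentiating the equation for $W$ gives the equation for $Z_l$.

The Jacobian of $\Gamma$ with respect to $(T,\beta_0,\nu_0,x_0)$ is smooth in $t$. It is invertible at $t=0$ because $\mu_t(0)\ne0$. Hence the Jacobian of $(\lambda,\alpha,\cP,\gamma)$ with respect to $\theta$ and its inverse are $\cO(|t|^{-C})$. The derivatives of $\cT q$ with respect to $(\lambda,\alpha,\cP,\gamma)$ are $-\lambda^{-1}\cT\Lambda q$, $-\lambda^{-1}\cT\nabla q$, $\cT\partial_\cP q$ and $\cT iq$. The chain rule gives the remaining claims.
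\end{proof}

\section{Modulation Estimates}
From here through Lemma \ref{flat}, $u$ is as in the first part of Theorem \ref{thm2}, with $T=0$.

\subsection{Geometrical decomposition}
Suppose that $\|v_n\|_2=\|Q\|_2$, $\|D^{1/2}v_n\|_2=\|D^{1/2}Q\|_2$ and $E(v_n)\to0$. Since $\|v_n\|_{p+1}\not\to0$, concentration-compactness gives a translated subsequence with a weak limit $v\neq0$. The Brezis--Lieb lemma gives $E(v)+E(v_n-v)\to0$. By \eqref{GN}, the convergence is then strong in $H^{1/2}$ and $v$ is an optimizer. So $v=Q$ up to phase and translation.

Consequently $u(t)$ is close to $Q$ modulo symmetries whenever $\|D^{1/2}u(t)\|_2$ is large. At such times we write
\[
u=\cT(q+\epsilon)=\tilde Q+\tilde u,\qquad \tilde Q=\cT q,\qquad |\cP|+\|\epsilon\|_{H^{1/2}}\ll1,
\]
with the orthogonality conditions
\begin{equation}\label{orth}
(i\epsilon,Z)=0\quad\text{for }Z\in\cZ,\qquad (i\epsilon,\rho)=0 .
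\end{equation}
The implicit function theorem applies because of \eqref{pair}. Indeed, at $\cP=0$ the matrix $((iZ',Z))_{Z,Z'\in\cZ}$ is invertible, $(Q,Z)=0$ for $Z\in\cZ$, and $(Q,\rho)\ne0$. The parameters are $C^1$ since $u\in C^1_tH^{-1/2}$, and $\lambda\sim\|D^{1/2}u\|_2^{-2}$.

Since $u$ and $q$ have the same mass,
\begin{equation}\label{mass}
(\epsilon,q)=-\tfrac12\|\epsilon\|_2^2 .
\end{equation}
By \eqref{orth} and \eqref{mass}, the scalar products in Lemma \ref{coer} satisfy
\begin{equation}\label{almost}
|(\epsilon,Q)|+\sum_{j=0}^d|(\epsilon,S_j)|+|(i\epsilon,\rho)|\lesssim(|\cP|+\|\epsilon\|_2)\|\epsilon\|_2 .
\end{equation}
We measure the remainder by
\[
\cN=\frac{\|\epsilon\|^2_{H^{1/2}}}{\lambda}=\|D^{1/2}\tilde u\|_2^2+\frac{\|\tilde u\|_2^2}\lambda,\qquad \cH=E_0-\frac{e(\cP)}\lambda .
\]

\begin{lemma}\label{apriori}
We have $|\cP|^2+\|\epsilon\|^2_{H^{1/2}}\lesssim\lambda E_0$ and $|b|\lesssim\lambda$. Moreover,
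\begin{gather}
\cH+\cO(\lambda^\infty)\sim\cN,\qquad \cH=E_0-e_1\beta^2+\cO(\lambda),\label{HN}\\
P_0=p_1\nu+\cO(\sqrt\lambda+\cN).\label{Pnu}
\end{gather}
\end{lemma}

\begin{proof}
Conservation of energy and \eqref{mass} give
\[
\lambda E_0=e(\cP)+(E'(q)+q,\epsilon)+\Big[\tfrac12\|\epsilon\|_{H^{1/2}}^2-\int G_q(\epsilon)\Big].
\]
By \eqref{Phi} and \eqref{orth}, the linear term equals $(\Phi_\cP,\epsilon)=\cO(|\cP|^\infty)$. By \eqref{G}, \eqref{almost} and Lemma \ref{coer}, the bracket is comparable to $\|\epsilon\|_{H^{1/2}}^2$. Also $e(\cP)\sim|\cP|^2$. This proves the first bound and the first relation in \eqref{HN}.

By \eqref{orth}, conservation of momentum reads $\lambda P_0=\pi(\cP)+P(\epsilon)$. This gives \eqref{Pnu} and $|b|\lesssim\lambda$. The second relation in \eqref{HN} now follows from \eqref{eexp}.
\end{proof}

\subsection{Modulation equations}
Let $\Mod=(m_\lambda,m_\alpha,m_\cP)$.

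\begin{lemma}\label{modlem}
We have
\begin{gather}
|\Mod|\lesssim\|\epsilon\|_2^2+\cO(\lambda^\infty),\qquad |m_\gamma|\lesssim\sqrt\lambda\,\|\epsilon\|_2+\cO(\lambda^\infty),\label{mod}\\
-2e_1m_a=\tfrac12\|\epsilon\|_2^2-(N_q(\epsilon),\Lambda q)+\cO(\sqrt\lambda\,\|\epsilon\|_2^2)+\cO(\lambda^\infty).\label{ma}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1. The linear terms.} Let
\[
\cK Z=(D+1-f'(q))Z-ia\Lambda Z+ib\cdot\nabla Z-iX\cdot\partial_\cP Z .
\]
Apply $\partial_j$, $\partial_a$, $\partial_{b_j}$ and $\Lambda+1$ to \eqref{Phi}. Using $\nabla\Lambda=(\Lambda+1)\nabla$ and $E''(q)\Lambda q=(\Lambda+1)E'(q)$, we find, up to $\cO(|\cP|^\infty)$,
\begin{align*}
\cK\partial_jq&=ia\partial_jq,& \cK\partial_aq&=i\Lambda q+i(\partial_aX)\cdot\partial_\cP q,\\
\cK\partial_{b_j}q&=-i\partial_jq+i(\partial_{b_j}X)\cdot\partial_\cP q,& \cK\Lambda q&=-q+ia\Lambda q+iX\cdot\partial_\cP q .
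\end{align*}
By \eqref{orth} and \eqref{mass}, up to $\cO(\lambda^\infty)$ the product $(\epsilon,\cK Z)$ equals $\frac12\|\epsilon\|_2^2$ for $Z=\Lambda q$ and vanishes for the other $Z\in\cZ$.

\textbf{Step 2. The laws for the parameters.} By \eqref{renorm},
\begin{equation}\label{eps}
\begin{aligned}
i\epsilon_s={}&(D+1-f'(q))\epsilon-ia\Lambda\epsilon+ib\cdot\nabla\epsilon-N_q(\epsilon)+\Theta\\
&+m_\gamma\epsilon+im_\lambda\Lambda\epsilon+im_\alpha\cdot\nabla\epsilon .
\end{aligned}
\end{equation}
Differentiating $(i\epsilon,Z)=0$ for $Z\in\cZ$ gives
\begin{equation}\label{sys}
-(\Theta,Z)=(\epsilon,\cK Z)-(N_q(\epsilon),Z)+\cO\big((|\Mod|+|m_\gamma|)\|\epsilon\|_2\big).
\end{equation}
The mass of $q$ is constant, so $(q,Z)=0$ and $m_\gamma$ does not occur on the left. The matrix that multiplies $\Mod$ is invertible. With \eqref{Nint} we obtain
\[
|\Mod|\lesssim\|\epsilon\|_2^2+|m_\gamma|\|\epsilon\|_2+\cO(\lambda^\infty).
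\]
Next pair \eqref{eps} with $\rho$. By \eqref{almost}, $(L\epsilon,\rho)=(\epsilon,S_0)=\cO(\sqrt\lambda\|\epsilon\|_2)$. Since $(Q,\rho)\neq0$,
\[
|m_\gamma|\lesssim\sqrt\lambda\|\epsilon\|_2+|\Mod|+\cO(\lambda^\infty).
\]
This proves \eqref{mod}. Finally $(\Theta,\Lambda q)=2e_1m_a+\cO(|\cP||\Mod|)+\cO(\lambda^\infty)$, so \eqref{sys} with $Z=\Lambda q$ gives \eqref{ma}.
\end{proof}

The last two lemmas and \eqref{Xexp} imply
\begin{equation}\label{rough}
\lambda_t=-a+\cO(\lambda),\qquad \alpha_t=\cO(\lambda),\qquad a_t=-\frac{a^2}{2\lambda}+\frac{m_a}\lambda+\cO(\lambda)=\cO(1).
\end{equation}
In particular $|(\sqrt\lambda)_t|\lesssim1$ wherever the decomposition is defined. Integrate this backwards from a sequence of times along which $\lambda\to0$. It follows that the decomposition exists for all $t$ near $0$, and that
\begin{equation}\label{small}
\lambda\lesssim t^2,\qquad\|\tilde u\|_2\lesssim|t|,\qquad\cN\lesssim1,\qquad|\alpha-x_0|\lesssim|t|^3
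\end{equation}
for some $x_0\in\R^d$. Hence $|u|^2\rightharpoonup\|Q\|_2^2\delta_{x_0}$. From now on $x_0=0$, which is automatic if $u$ is radial.

If $E_0=0$, then $a=0$ and $|\lambda_t|\lesssim\lambda$, so $\lambda$ cannot tend to $0$. Thus $E_0>0$. By \eqref{HN} and \eqref{rough},
\begin{equation}\label{beta}
\limsup_{t\to0^-}|\beta|\le\beta_0,\qquad \sqrt{\lambda(t)}=\frac12\int_t^0\beta\,d\tau+\cO(t^2).
\end{equation}
Since $\sqrt\lambda\,\|D^{1/2}u\|_2\to\|D^{1/2}Q\|_2$, this proves \eqref{rate}, and with it the first part of Theorem \ref{thm2}.

\section{Refined Virial Bounds}
For $R>0$ we set
\[
\chi_R=\chi\Big(\frac{x-\alpha}R\Big),\quad \bw_R=R\,\bw\Big(\frac{x-\alpha}R\Big),\quad \cN_R=\|D^{1/2}(\chi_R\tilde u)\|_2^2+\frac{\|\tilde u\|_2^2}\lambda .
\]
Let $V[\bh]=\frac12(i\tilde u,\Lambda_\bh\tilde u)$, and let $V'[\bh]$ be its time derivative with $\bh$ held fixed. For time-dependent fields, $\frac d{dt}V[\bh]=V'[\bh]+V[\partial_t\bh]$.

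\begin{lemma}[Localized virial estimate]\label{virial}
There are $A_0,c,C>0$ such that, for $t$ near $0$ and all $R\ge A_0\lambda$,
\[
V'[\bw_R]-\frac{2e_1m_a}\lambda\ge c\,\cN_R-C\lambda^\sigma\cN+\cO(\lambda^\infty).
\]
\end{lemma}

\begin{proof}
Put $A=R/\lambda$, $\bh(y)=A\bw(y/A)$ and $\phi(y)=\chi(y/A)$. By \eqref{resid},
\[
i\lambda\partial_t\tilde u=\cT\big[D\epsilon-f(q+\epsilon)+f(q)+\Theta\big].
\]
Together with \eqref{id2}, this gives
\begin{equation}\label{vid}
\lambda V'[\bw_R]=\tfrac12([D,\Lambda_\bh]\epsilon,\epsilon)-\frac1d\int\dv\bh\,G_q(\epsilon)+(N_q(\epsilon),\Lambda_\bh q)-(\Lambda_\bh\Theta,\epsilon).
\end{equation}
To justify \eqref{vid} in $H^{1/2}$, insert $\tilde u=u-\tilde Q$ in $V$. Differentiate the term quadratic in $u$ by \eqref{locmom}, and the other terms by \eqref{hw} and \eqref{resid}. At a fixed time, the resulting expression and the right side of \eqref{vid} are continuous functions of $\epsilon\in H^{1/2}$. They agree for Schwartz $\epsilon$, hence always.

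We add \eqref{ma} to \eqref{vid}. Since $|\bh|\le|y|$ and $|\dv\bh|\lesssim1$, \eqref{mod} gives
\[
|(\Lambda_\bh\Theta,\epsilon)|\lesssim\sqrt\lambda\|\epsilon\|_2^2+\cO(\lambda^\infty).
\]
Since $\bh=y$ for $|y|\le A$, \eqref{Nint} gives $|(N_q(\epsilon),\Lambda_\bh q-\Lambda q)|\lesssim A^{-2}\|\epsilon\|_2^2$. By \eqref{G} and the decay of $Q$,
\[
\frac1d\int\dv\bh\,G_q(\epsilon)=\tfrac12(f'(Q)\phi\epsilon,\phi\epsilon)+\cO\big(A^{-2}\|\epsilon\|_2^2+\lambda^\sigma\|\epsilon\|_{H^{1/2}}^2\big).
\]
With \eqref{garding}, we conclude that $\lambda V'[\bw_R]-2e_1m_a$ is at least
\[
\tfrac12(L(\phi\epsilon),\phi\epsilon)+\tfrac12\int(1-\phi^2)|\epsilon|^2-CA^{-1}\|\epsilon\|_2^2-C\lambda^\sigma\|\epsilon\|_{H^{1/2}}^2+\cO(\lambda^\infty).
\]
By \eqref{almost}, the scalar products of $\phi\epsilon$ in Lemma \ref{coer} are $\cO((\sqrt\lambda+A^{-1})\|\epsilon\|_2)$. That lemma gives the claim for large $A_0$.
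\end{proof}

\begin{lemma}\label{integrated}
There is $\kappa>0$ such that, for $t_1<0$ near $0$,
\[
\int_{t_1}^0\Big[\cN_{\kappa|t|}+\Big(\beta-\frac{2\sqrt\lambda}{|t|}\Big)^2\Big]\frac{dt}{|t|}<\infty .
\]
\end{lemma}

\begin{proof}
Take $R=\kappa|t|$, which exceeds $A_0\lambda$ near $0$. Let $y'=(x-\alpha)/R$ and $\bh=\bw_R/|t|=\kappa\bw(y')$. Then
\[
\partial_t\bh=\frac\kappa{|t|}\chi^2(y')\,y'-\frac1{|t|}(\alpha_t\cdot\nabla)\bw(y').
\]
The first term contributes $\frac\kappa{2|t|}\Im\int\overline{\chi_R\tilde u}\;y'\cdot\nabla(\chi_R\tilde u)$ to $V[\partial_t\bh]$. Hence \eqref{mult} gives
\[
|V[\bh]|\lesssim1,\qquad|V[\partial_t\bh]|\le C\kappa|t|^{-1}\cN_R+C,
\]
with $C$ independent of $\kappa$. Next, \eqref{rough} and \eqref{small} give the identity
\[
\frac{m_a}{\lambda|t|}=\frac d{dt}\Big(\frac a{|t|}-\frac\lambda{t^2}\Big)+\frac1{2|t|}\Big(\beta-\frac{2\sqrt\lambda}{|t|}\Big)^2+\cO(1).
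\]
Divide the estimate of Lemma \ref{virial} by $|t|$ and fix $\kappa$ small. We obtain
\[
\frac d{dt}\Big[V[\bh]-2e_1\Big(\frac a{|t|}-\frac\lambda{t^2}\Big)\Big]\ge\frac{c\,\cN_R}{2|t|}+\frac{e_1}{|t|}\Big(\beta-\frac{2\sqrt\lambda}{|t|}\Big)^2-C|t|^{2\sigma-1}.
\]
The bracket on the left is bounded, so the lemma follows by integration.
\end{proof}

\section{Vanishing of the Exterior Energy}
Outside the cone $|x|\le\kappa|t|$ the mass tends to zero. Energy could still survive there by moving to infinite frequency. The next lemma excludes this, and it is the only place where (a), (b) or (c) is used.

\begin{lemma}\label{exterior}
Under (a), (b) or (c), we have $\cN\lesssim\cN_{\kappa|t|}+o(1)$ as $t\to0^-$.
\end{lemma}

\begin{proof}
Let $R=\kappa|t|$ and $\ell=R/100$, and set
\[
z=u-\chi(x/\ell)\tilde Q,\qquad g=D(u-z),\qquad \zeta=1-\chi\Big(\frac x{10\ell}\Big),\qquad\tilde\chi=\chi\Big(\frac x{30\ell}\Big).
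\]
Then $z=u$ for $|x|\ge2\ell$. For $|x|\ge\ell$ we have $|\nabla^n\tilde Q|\lesssim\lambda^{d/2+1}|x|^{-d-1-n}$, and therefore $\|z-\tilde u\|_{H^{1/2}}\lesssim|t|$. By \eqref{small}, \eqref{mult} and the Gagliardo--Nirenberg inequality,
\begin{equation}\label{zb}
\begin{gathered}
\|z\|_2\lesssim|t|,\qquad\|z\|_{H^{1/2}}\lesssim1,\qquad\|z\|_{p+1}^{p+1}\lesssim|t|^{2/d},\\
\|D^{1/2}(\chi_Rz)\|_2^2\lesssim\cN_R+|t| .
\end{gathered}
\end{equation}
Away from the origin the kernel of $D$ is a multiple of $|x|^{-d-1}$. Since $\|\tilde Q\|_1\lesssim|t|^d$,
\begin{equation}\label{gb}
|g|+|x||\nabla g|\lesssim|t|^d|x|^{-d-1}\qquad\text{for }|x|\ge4\ell .
\end{equation}

\textbf{Step 1. Energy at frequencies below $2^j$.} Let $J_j$ be convolution with $2^{jd}\varphi(2^j\cdot)$, where $\varphi\ge0$ is a smooth radial function of integral one supported in the unit ball. Define $t_j<0$ by $\ell(t_j)=2^{-j}$. For $t\le t_j$ put
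\begin{gather*}
U=J_jz,\qquad r=J_jf(z)-f(U),\qquad B=D(\zeta U)-\zeta f(U),\\
\cE_j=\tfrac12\|D^{1/2}(\zeta U)\|_2^2-\int\zeta^2F(U).
\end{gather*}
Near the support of $\zeta$ we have $U=J_ju$ and $J_jf(z)=J_jf(u)$. Hence $i\zeta U_t=B-[D,\zeta]U-\zeta r+\zeta J_jg$, and
\begin{equation}\label{flux}
\begin{aligned}
\frac{d\cE_j}{dt}=(B,i\zeta r)&+(B,i[D,\zeta]U)+(D(\zeta U),\zeta_tU)\\
&-(B,i\zeta J_jg)-2\int\zeta\zeta_tF(U).
\end{aligned}
\end{equation}

We bound the last four terms uniformly in $j$. Since $\tilde\chi U=\tilde\chi J_j(\chi_Rz)$, the estimates \eqref{mult}, \eqref{local} and \eqref{zb} give
\[
|(D(\zeta U),i[D,\zeta]U)|+|(D(\zeta U),\zeta_tU)|\lesssim|t|^{-1}\cN_R+1 .
\]
By \eqref{calderon} and \eqref{zb},
\[
|(\zeta f(U),i[D,\zeta]U)|+\int|\zeta_t|F(U)\lesssim|t|^{2/d-1}.
\]
By \eqref{gb},
\[
|(B,i\zeta J_jg)|\lesssim\|z\|_2\|\nabla(\zeta J_jg)\|_2+\|\zeta J_jg\|_{p+1}\lesssim|t|^{\frac d2-1}+|t|^{\frac d{p+1}-1}.
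\]
By Lemma \ref{integrated}, these four terms are bounded by a function $h(t)$ that is integrable up to $0$ and independent of $j$. At the final time, $\cE_j(t_j)\lesssim2^j\|z(t_j)\|_2^2\lesssim2^{-j}$. Therefore
\begin{equation}\label{Ej}
\cE_j(t)\le C2^{-j}+\int_t^0h\,d\tau+\int_t^{t_j}\|B\|_2\|\zeta r\|_2\,d\tau .
\end{equation}

\textbf{Step 2. The flux through frequency $2^j$.} Let
\[
\varrho_j=|z-U|+2^{-j}|\nabla U|,\qquad c_j(t)=2^{j/2}\|\varrho_j\|_2 .
\]
Taking the modulus does not increase the $H^{1/2}$ norm, so $\|\varrho_j\|_{H^{1/2}}\lesssim1$. Plancherel's theorem and $\sum_j2^j\min\{1,2^{-j}|\xi|\}^2\lesssim|\xi|$ give
\begin{equation}\label{cj}
\sum_jc_j(t)^2\lesssim1 .
\end{equation}
The inequality $\|f(U)\|_2\lesssim\|U\|_2^{2/d}\|\nabla U\|_2$ and \eqref{zb} give $\|B\|_2\lesssim2^{j/2}c_j+1$.

Next we use a commutator formula in the manner of \cite{CET}:
\[
r(x)=\int\varphi(y)\,N_{U(x)}\big(z(x-2^{-j}y)-U(x)\big)\,dy .
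\]
It holds because the linear term has mean zero. For $|y|\le1$ we have
\[
|z(x-2^{-j}y)-U(x)|\le\varrho_j(x-2^{-j}y)+\int_0^1\varrho_j(x-\theta2^{-j}y)\,d\theta .
\]
By \eqref{Npt} and Minkowski's inequality,
\[
\|\zeta r\|_2\lesssim\|\varrho_j\|^p_{L^{2p}(|x|\ge9\ell)}+\mathbf 1_{d=1}\|U\|_\infty\|\varrho_j\|_4^2 .
\]
The right side is $\lesssim k_j(t)\|\varrho_j\|_2$, where $k_j$ is as follows.
\begin{itemize}
\item In case (a), $k_j=\sqrt j$. Indeed, $\|\varrho_j\|_6^3+\|\varrho_j\|_4^2\lesssim\|\varrho_j\|_2$ by the Gagliardo--Nirenberg inequality. Also $\|U\|_\infty\lesssim\sqrt j\,\|z\|_{H^{1/2}}$ by Cauchy--Schwarz in frequency.
\item In case (b), $k_j=|t|^{-(d-1)/d}$. This is \eqref{radial} for the function $(1-\chi(x/4\ell))\varrho_j$, which is radial and bounded in $H^{1/2}$.
\item In case (c) with $d\ge2$, $k_j=\|u\|^{2/d}_{L^\infty(|x|\ge8\ell)}=o(1/|t|)$, by H\"older's inequality.
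\end{itemize}
In each case,
\begin{equation}\label{Pi}
\|B\|_2\|\zeta r\|_2\lesssim k_j(t)\big(c_j(t)^2+2^{-j}\big).
\end{equation}

\textbf{Step 3. Averaging over frequencies.} Fix $t$ near $0$ and average \eqref{Ej} over $n<j\le2n$. By \eqref{cj} and \eqref{Pi}, the average of the last term is at most
\[
\frac Cn\int_t^{t_{2n}}k_{2n}(\tau)\,d\tau .
\]
This tends to $0$ as $n\to\infty$ in all three cases. In case (c) we use $\log(1/|t_{2n}|)\lesssim n$. Since $J_jz(t)\to z(t)$ in $H^{1/2}$, we obtain
\[
\tfrac12\|D^{1/2}(\zeta z)(t)\|_2^2\le\int F(z(t))+\int_t^0h\,d\tau=o(1).
\]
Hence $\|D^{1/2}(\zeta\tilde u)\|_2\to0$. Finally $(1-\zeta)\tilde u=(1-\zeta)\chi_R\tilde u$, so \eqref{mult} completes the proof.
\end{proof}

\begin{remark}\label{rem1d}
Let $d=1$ and let $u\in C(I;H^{1/2})$ merely satisfy \eqref{hw} in $H^{-1/2}$. Apply Step 2 with $z=u$ and $\zeta=1$. On compact intervals, $J_ju$ obeys the energy law and \eqref{locmom} up to errors $\cO(\|J_ju\|_{H^1}\|r\|_2)=\cO(\sqrt j(c_j^2+2^{-j}))$. Averaging as in Step 3 shows that $u$ obeys both laws exactly. So case (a) covers the whole energy class.
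\end{remark}

\section{Backwards Propagation of Smallness}
We first show that if the bubble carries all the energy along one sequence of times, then $u$ agrees with $W$ to infinite order. Here $W$ is built from $E_0=E(u)$ and $P_0=P(u)$.

\begin{lemma}\label{flat}
If $\limsup_{t\to0^-}\beta=\beta_0$, then $\|u-e^{i\gamma_0}W\|_{H^{1/2}}=\cO(|t|^\infty)$ for some $\gamma_0\in\R$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The mixed functional.} Choose $t_n\to0^-$ with $\beta(t_n)\to\beta_0$. Then $a(t_n)>0$, and $\cN(t_n)\to0$ by \eqref{HN}.

Lemmas \ref{EP} and \ref{apriori} give $\partial_ae=2e_1a+\cO(\lambda)$ and $|\partial_be|+|e|\lesssim\lambda$. By \eqref{eflow} and \eqref{mod},
\[
\cH_t=-\frac{m_\cP\cdot\partial_\cP e-m_\lambda e}{\lambda^2}+\cO(\lambda^\infty)=-\frac{2e_1a\,m_a}{\lambda^2}+\cO(\cN)+\cO(\lambda^\infty).
\]
Take $R=A_0\lambda$ and set
\[
\mathcal J=\cH+\frac a\lambda V[\bw_R].
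\]
By \eqref{mult} and \eqref{rough},
\[
|V[\bw_R]|\lesssim\lambda\cN,\qquad|V[\partial_t\bw_R]|\lesssim\sqrt\lambda\,\cN,\qquad|(a/\lambda)_t|\lesssim1/\lambda .
\]
Hence $\mathcal J+\cO(\lambda^\infty)\sim\cN$. Wherever $a\ge0$, Lemma \ref{virial} gives
\begin{equation}\label{Jt}
\mathcal J_t\ge-C(1+a\lambda^{\sigma-1})\cN+\cO(|t|^\infty).
\end{equation}

\textbf{Step 2. Decay of the remainder.} Suppose that $a\ge0$ on $[t,t_n]$. By \eqref{rough} and \eqref{small},
\[
\int_t^{t_n}(1+a\lambda^{\sigma-1})\,d\tau\lesssim|t|^{2\sigma}.
\]
For $|t|$ small, independently of $n$, integration of \eqref{Jt} therefore gives
\[
\sup_{[t,t_n]}\cN\lesssim\cN(t_n)+\cO(|t|^\infty).
\]
By \eqref{HN}, this implies $e_1\beta^2\ge E_0/2$ on $[t,t_n]$. By continuity, $a$ stays positive on $[t_1,t_n]$ for some $t_1<0$ independent of $n$. Letting $n\to\infty$, we obtain $\cN=\cO(|t|^\infty)$ and $\beta\to\beta_0$.

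\textbf{Step 3. The parameters.} Now $\lambda\sim t^2$ by \eqref{beta}, $\nu\to\nu_0$ by \eqref{Pnu}, and $|\Mod|+|m_\gamma|=\cO(|t|^\infty)$ by \eqref{mod}. So $\Gamma$ solves the smooth system \eqref{ode} up to $\cO(|t|^\infty)$ and tends to $\Gamma^*(0)$. Gronwall's inequality gives $\Gamma-\Gamma^*=\cO(|t|^\infty)$. Then $(\gamma-\gamma^*)_t=\cO(|t|^\infty)$, and the lemma follows.
\end{proof}

The next lemma serves for both existence and uniqueness. From here on, $\lambda$, $\cP$, $q$ and $\cT$ refer to the parameters \eqref{laws} of $W$.

\begin{lemma}[Backward stability]\label{stab}
Let $w\in C_tH^2\cap C_t^1H^1$, defined for small $t<0$, satisfy
\begin{equation}\label{close}
|w-W|+|\partial_t(w-W)|\le\cO(|t|^\infty)|W|,
\end{equation}
and put $\psi=i\partial_tw-E'(w)$. There are $N_0$, $C$ and $t_*<0$ with the following property. Let $t_*\le t'<t_1\le0$, and let $u$ be a solution on $[t',t_1)$ such that
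\[
\|u-w\|_{H^{1/2}}\le|t|^{N_0},\qquad \lim_{t\to t_1}\|u-w\|_{H^{1/2}}=0 .
\]
Then, for $t\in[t',t_1)$,
\[
\|u(t)-w(t)\|_2^2\le C\int_t^{t_1}|\tau|^{-C}\|\psi(\tau)\|_{H^{1/2}}^2\,d\tau .
\]
\end{lemma}

\begin{proof}
Let $v=u-w=\cT\varepsilon$. In this proof $\|\cdot\|$ is the $H^{1/2}$ norm. We have $\|\varepsilon\|\le|t|^{N_0}$ and
\begin{equation}\label{veq}
iv_t=Dv-f'(w)v-N_w(v)-\psi .
\end{equation}
The constants below do not depend on $N_0$, once $N_0$ is large.

\textbf{Step 1. Relative energy.} Let $\cE=E(u)-E(w)-(E'(w),v)$. Conservation of $E(u)$, equation \eqref{veq} and \eqref{id1} give
\begin{align}
\cE_t&=-(w_t,N_w(v))+(i\psi,E'(u)-E'(w)),\notag\\
\tfrac12\tfrac d{dt}\|v\|_2^2&=(iw,N_w(v))-(\psi,iv).\label{L2}
\end{align}
All pairings here are between $H^{1/2}$ and $H^{-1/2}$. We have
\[
\lambda W_t-iW=\cT(X\cdot\partial_\cP q+a\Lambda q-b\cdot\nabla q),
\]
so $|\lambda w_t-iw|\lesssim|t||W|$. By \eqref{Nint} and \eqref{G}, $\int|W||N_w(v)|+|\cE|\lesssim\lambda^{-1}\|\varepsilon\|^2$. Hence $\mathcal F=\lambda\cE+\frac12\|v\|_2^2$ satisfies
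\[
|\mathcal F_t|\lesssim\frac{\|\varepsilon\|^2}{|t|}+|t|^{-C}\|\psi\|^2,\qquad \mathcal F=\tfrac12(L\varepsilon,\varepsilon)+\cO(|t|^{2\sigma}\|\varepsilon\|^2).
\]

\textbf{Step 2. Scalar products.} Let $\omega_l=(iv,Z_l)$. By Lemma \ref{modes}, \eqref{close} and \eqref{veq},
\[
|\partial_t\omega_l|\lesssim|t|^{-C}\big(\|\varepsilon\|^2+\|\psi\|\big)+\cO(|t|^\infty)\|\varepsilon\| .
\]
Put $\Omega^2=|t|^{-2K}\sum_l\omega_l^2$. By Lemma \ref{modes}, we can fix $K$ so that $|(i\varepsilon,Z)|\lesssim|t|\Omega$ for all $Z\in\cZ\cup\{iq\}$. Then
\begin{equation}\label{sp}
|(\varepsilon,Q)|+\sum_{j=0}^d|(\varepsilon,S_j)|\lesssim|t|(\Omega+\|\varepsilon\|).
\end{equation}
Let $\omega_0=(i\varepsilon,\rho)$. Rescale \eqref{veq} as in \eqref{renorm} and use $L_+\rho=S_0$. This gives
\[
\lambda\,\partial_t\omega_0=(\varepsilon,S_0)+\cO(|t|\|\varepsilon\|+\|\psi\|).
\]
If $N_0$ is large compared with $K$, these bounds imply
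\[
|\partial_t(\Omega^2)|+|\partial_t(\omega_0^2)|\lesssim\frac{\Omega^2+\|\varepsilon\|^2}{|t|}+|t|^{-C}\|\psi\|^2 .
\]

\textbf{Step 3. Conclusion.} Let $\mathcal G=\mathcal F+C_1(\Omega^2+\omega_0^2)$ with $C_1$ large. By Lemma \ref{coer} and \eqref{sp}, $\mathcal G\sim\|\varepsilon\|^2+\Omega^2$. Thus $|\mathcal G_t|\le C_2\mathcal G/|t|+C|t|^{-C}\|\psi\|^2$, and
\[
\frac d{dt}\big(|t|^{-C_2}\mathcal G\big)\ge-C|t|^{-C-C_2}\|\psi\|^2 .
\]
For large $N_0$ we have $|t|^{-C_2}\mathcal G\to0$ as $t\to t_1$, also when $t_1=0$. Integration over $[t,t_1)$ proves the lemma.
\end{proof}

\section{Existence and Uniqueness of Minimal Mass Blowup Solutions}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $0\le\theta\le d+1$ define
\[
\|g\|_{\cX^k_\theta}=\sup_{x\in\R^d}\langle x\rangle^\theta\|g\|_{H^k(B(x,1))},\qquad\cX=\cX_{d+1}^k .
\]
Then $\cX\subset H^k\subset\cX_0^k$, and $\cX^k_0$ is a Banach algebra.

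For $|t|\le1$ and $|x|\ge2$, the kernel of $e^{-itD}$ is a constant multiple of $t(|x|^2-t^2)^{-(d+1)/2}$. Decompose $g$ by a smooth partition of unity at scale one. For the nearby pieces use that $e^{-itD}$ is unitary on $H^k$, and for the others use
\[
\sum_{n\in\mathbb Z^d}\langle x-n\rangle^{-d-1}\langle n\rangle^{-\theta}\lesssim\langle x\rangle^{-\theta}.
\]
This shows that $e^{-itD}$ is bounded on $\cX_\theta^k$, uniformly for $|t|\le1$. In the same way, $D$ maps $\cX$ into $\cX_{d+1}^{k-1}$.

\textbf{Step 1. Local solutions near $W$.} We have
\[
|t|^{C}\lesssim\langle x\rangle^{d+1}|W|\lesssim|t|^{-C},\qquad|\nabla^nW|\lesssim\lambda^{-n}|W| .
\]
Moreover $N_W(v)=f(W)N_1(v/W)$. Near $0$, the function $N_1(z)$ is a convergent power series in $z,\bar z$ that starts at degree two. Hence, on a ball $\|v\|_\cX\le|t|^{C_3}$, the map $N_W$ is Lipschitz in $\cX$ and
\begin{equation}\label{quad}
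\|N_W(v)\|_\cX\lesssim|t|^{-C}\|v\|_\cX^2 .
\end{equation}
Let $t_n\to0^-$. By contraction in $L^\infty_t\cX\cap C_tH^k$, the problem
\begin{equation}\label{vn}
i\partial_tv=Dv-f'(W)v+g,\qquad g=-N_W(v)-\psi_W,\qquad v(t_n)=0,
\end{equation}
has a backward solution $v=v_n$, and $W+v$ is a solution of \eqref{hw}.

Fix a large $N_1>\max\{N_0,C_3\}$, where $N_0$ is given by Lemma \ref{stab} for $w=W$. Suppose that $\|v\|_\cX\le|t|^{N_1}$ on $[t',t_n]\subset[t^*,0)$. For a normed space $Y$ write $[v;Y]_N=\sup_{[t',t_n]}|t|^{-N}\|v\|_Y$. Lemma \ref{stab} gives $[v;L^2]_N\le C_N$ for every $N$, uniformly in $n$ and $t'$.

\textbf{Step 2. Higher norms.} For $1\le l\le k$, the function $h=\langle D\rangle^{l-1/2}v$ solves $ih_t=(D-f'(W))h+g'$. The commutator of $\langle D\rangle^{l-1/2}$ with $f'(W)$ has order $l-\frac32$, so
\[
\|g'\|_{H^{1/2}}\lesssim|t|^{-C}\|v\|_{H^{l-1}}+\|g\|_{H^l}.
\]
The quantity $\mathcal I=((D-f'(W))h,h)$ satisfies
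\[
\mathcal I_t=-2\big((D-f'(W))h,ig'\big)-\big(\partial_t[f'(W)]h,h\big).
\]
Since $\|h\|_2^2\le\|v\|_{H^l}\|v\|_{H^{l-1}}$, we obtain
\[
|\mathcal I_t|+\big|\mathcal I-\|\langle D\rangle^lv\|_2^2\big|\lesssim|t|^{-C}\|v\|_{H^l}\big(\|v\|_{H^{l-1}}+\|g\|_{H^l}\big).
\]
Integration gives $[v;H^l]_N\lesssim[v;H^{l-1}]_{N+C}+[g;\cX]_{N+C}$.

The derivatives of $f'(W)$ up to order $k$ are $\cO(|t|^{-C}\langle x\rangle^{-2})$. So Duhamel's formula gives
\[
[v;\cX^k_\theta]_N\lesssim[v;\cX^k_{\theta-1}]_{N+C}+[g;\cX]_N,\qquad\theta=1,\dots,d+1 .
\]
The constants in these two families of estimates do not depend on $N\ge0$ or on $N_1$. We chain them and use \eqref{quad}:
\[
[v;\cX]_N\le C_N+C|t^*|^{N_1-C}[v;\cX]_N .
\]
For $N_1$ large and $|t^*|$ small, this gives $[v;\cX]_N\le2C_N$ for every $N$.

With $N=N_1+2$ and $|t^*|$ small, we get $\|v\|_\cX\le|t|^{N_1+1}$. The contraction argument then extends $v$ to the left of $t'$ with the bound $|t|^{N_1}$, by a step that is uniform on $[t^*,t_n]$. Hence $v_n$ exists on $[t^*,t_n]$, and $\|v_n\|_\cX=\cO(|t|^\infty)$ uniformly in $n$.

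\textbf{Step 3. Compactness.} By \eqref{vn}, $\partial_tv_n$ is bounded in $H^{k-1}$. The embedding $\cX\subset H^{k-1}$ is compact. So a subsequence converges in $C_{loc}([t^*,0);H^{k-1})$ to a solution $v$ of the differential equation in \eqref{vn}, and
\begin{equation}\label{vflat}
\|v\|_\cX+\|\partial_tv\|_{\cX_{d+1}^{k-1}}=\cO(|t|^\infty).
\end{equation}
Duhamel's formula shows that $u^*=W+v$ belongs to $C([t^*,0);H^k)$. Its mass, energy and momentum are the limits at $t=0$ of those of $W$. By Lemmas \ref{profile} and \ref{EP}, these limits are $\|Q\|_2^2$, $e_1\beta_0^2=E_0$ and $p_1\nu_0=P_0$.

Since $k-1>d/2$, the bound \eqref{vflat} implies \eqref{close} for $w=u^*$. Now \eqref{asym} and the blowup speed follow from \eqref{laws}, from $q=Q+\cO(|t|)$ in $\cY$, and from $\langle y\rangle|\nabla Q|\lesssim Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The first part was proved in Section 3, and we may assume $T=0$ and $x_0=0$. In the next two paragraphs $\lambda$ and $\beta$ are the parameters of $u$. We check that $\limsup\beta=\beta_0$.

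In case (d), $\sqrt\lambda/|t|\to\beta_0/2$ along a sequence of times, and the claim follows from \eqref{beta}.

In the other cases, Lemma \ref{integrated} gives times $t_n\to0^-$ along which $\cN_{\kappa|t|}\to0$ and $\beta-2\sqrt\lambda/|t|\to0$. In particular $\liminf\beta(t_n)\ge0$. Lemma \ref{exterior} gives $\cN(t_n)\to0$, so $\beta(t_n)\to\beta_0$ by \eqref{HN}.

Lemma \ref{flat} and \eqref{vflat} now give $\|e^{-i\gamma_0}u-u^*\|_{H^{1/2}}=\cO(|t|^\infty)$. Apply Lemma \ref{stab} with $w=u^*$, $\psi=0$ and $t_1=0$. It shows that $v=e^{-i\gamma_0}u-u^*$ vanishes near $t=0$. On compact subintervals of the common interval of existence, \eqref{L2} and \eqref{Npt} give $|\frac d{dt}\|v\|_2^2|\le C\|v\|_2^2$. Hence $v$ vanishes on that whole interval.
\end{proof}

\appendix
\section{Regularity and decay}

\begin{lemma}\label{decay}
The ground state belongs to $\cY$, and $D$ is continuous on $\cY$. If $h\in H^1$ and $L_+h$ or $L_-h$ belongs to $\cY$, then $h\in\cY$.
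\end{lemma}

\begin{proof}
Let $\cY_m$ be defined by $|\nabla^ng|\lesssim_n\langle y\rangle^{-d-1-\min\{n,m\}}$, so that $\cY=\bigcap_m\cY_m$. The kernel of $(D+1)^{-1}$ is
\[
K(y)=c_d\int_0^\infty e^{-\tau}\tau(\tau^2+|y|^2)^{-(d+1)/2}\,d\tau .
\]
It lies in $L^r$ for all $r\ge1$ close to $1$. Both $K$ and the kernel of $D$ are sums of a compactly supported distribution and an element of $\cY$.

Convolution with such a kernel is continuous on $\cY_m$. This is clear for the compactly supported part. For the other part, at a point $y$ with $|y|\ge1$, split $g=\chi(4\cdot/|y|)g+(1-\chi(4\cdot/|y|))g$. Put the derivatives on the kernel in the first piece, and on the function in the second.

Suppose that $h\in L^2$ and $|L_\pm h|\lesssim Q$. Then $h=K*(cQ^{p-1}h+L_\pm h)$ with $c\in\{1,p\}$. Repeated use of Young's inequality gives $h\in L^\infty$. We have $Q^{p-1}\lesssim\langle y\rangle^{-2}$, and $K*\langle y\rangle^{-\theta}\lesssim\langle y\rangle^{-\theta}$ for $0\le\theta\le d+1$. A finite iteration gives $|h|\lesssim Q$.

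Assume that $|\nabla^jQ|\lesssim Q$ for $j\le n$. Then $Q^p\in H^n$, so $Q\in H^{n+1}$. Differentiating the equation gives $|L_+\nabla^{n+1}Q|\lesssim Q^p$, and hence $|\nabla^{n+1}Q|\lesssim Q$. Thus $Q\in\cY_0$. If $Q\in\cY_m$, multiplication by $Q^{p-1}$ maps $\cY_m$ into $\cY_{m+1}$, so $Q=K*Q^p\in\cY_{m+1}$. The same two inductions apply to $h$.
\end{proof}

\section{Coercivity and nonlinear estimates}
The first lemma is known for $d\le2$ \cite{KLR,GL1}. We include a proof for all $d$.

\begin{lemma}\label{coer}
There are $c,C>0$ such that, for all $g\in H^{1/2}$,
\[
(Lg,g)\ge c\|g\|_{H^{1/2}}^2-C\Big[(g,Q)^2+\sum_{j=0}^d(g,S_j)^2+(ig,\rho)^2\Big].
\]
\end{lemma}

\begin{proof}
The form $(Lg,g)$ is a compact perturbation of $\|g\|^2_{H^{1/2}}$. So it suffices to prove that it is positive on every $g=g_1+ig_2\ne0$ for which the bracket vanishes. By \eqref{GN}, $Q$ minimizes $E$ at fixed mass. Hence $L_+\ge0$ on $Q^\perp$, and $(Lg,g)\ge0$.

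If $(Lg,g)=0$, then $g_2\in\R Q$ and $L_+g_1\in\R Q$. The latter means that $g_1\in\operatorname{span}\{\Lambda Q,\partial_jQ\}$. By \eqref{pair}, the orthogonality conditions force $g=0$.
\end{proof}

\begin{lemma}
For $v,w\in\mathbb C$,
\begin{equation}\label{Npt}
\begin{aligned}
|N_w(v)|&\lesssim|v|^p+\mathbf 1_{d=1}|w||v|^2,\\
|w||N_w(v)|&\lesssim|w|^{p-1}|v|^2+\mathbf 1_{d=1}|w||v|^3 .
\end{aligned}
\end{equation}
For functions with $|w-Q|\le\delta Q$ and $\|v\|_{H^{1/2}}\le\delta\le\frac12$, and for $A\ge0$,
\begin{gather}
\int_{|y|\ge A}Q|N_w(v)|\lesssim\langle A\rangle^{-2}\|v\|_2^2,\label{Nint}\\
\int\big|G_w(v)-\tfrac12f'(Q)v\cdot v\big|\lesssim\delta^{2\sigma}\|v\|_{H^{1/2}}^2 .\label{G}
\end{gather}
Finally, for $v,w\in H^{1/2}$ in \eqref{id1} and $v,w\in H^1$ in \eqref{id2},
\begin{align}
(f(w+v)-f(w),iv)&=-(N_w(v),iw),\label{id1}\\
(f(w+v)-f(w),\Lambda_\bh v)&=\frac1d\int\dv\bh\,G_w(v)-(N_w(v),\Lambda_\bh w).\label{id2}
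\end{align}
\end{lemma}

\begin{proof}
For $d=1$, $f$ is a cubic polynomial. For $d\ge2$, $f'$ is H\"older continuous of order $p-1$ and $|f''(w)|\lesssim|w|^{p-2}$. Taylor's formula gives \eqref{Npt}, after separating the cases $|v|\le|w|/2$ and $|v|>|w|/2$. It also bounds the integrand in \eqref{G} by $C(\delta|v|^2+|v|^{p+1}+\mathbf 1_{d=1}|v|^3)$. Then \eqref{Nint} and \eqref{G} follow from the decay of $Q$, the Sobolev inequality and, for $d=1$, the bound $\|v\|_3^3\lesssim\|v\|_2^2\|v\|_{H^{1/2}}$.

The gradients of $G_w(v)$ in $v$ and $w$ are $f(w+v)-f(w)$ and $N_w(v)$. Invariance of $G$ under a common phase rotation gives \eqref{id1}. Since $G$ is homogeneous of degree $p+1$, the two scalar products in \eqref{id2} add up to
\[
\int\Big(\bh\cdot\nabla[G_w(v)]+\frac{p+1}2\dv\bh\,G_w(v)\Big)=\frac1d\int\dv\bh\,G_w(v).\qedhere
\]
\end{proof}

\section{Localization estimates}

\begin{lemma}
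Let $R>0$ and $\|g\|_{(R)}^2=\|D^{1/2}g\|_2^2+R^{-1}\|g\|_2^2$. Then
\begin{gather}
\begin{aligned}
\|\phi(\cdot/R)g\|_{(R)}&\lesssim\|\phi\|_{W^{1,\infty}}\|g\|_{(R)},\\
|(ig,\Lambda_{\bh(\cdot/R)}g)|&\lesssim\|\bh\|_{W^{1,\infty}}\|g\|_{(R)}^2,
\end{aligned}\label{mult}\\
([D,\Lambda_{R\bw(\cdot/R)}]g,g)\ge\|D^{1/2}(\chi(\cdot/R)g)\|_2^2-CR^{-1}\|g\|_2^2 .\label{garding}
\end{gather}
Let $\zeta=1-\chi(\cdot/R)$, $\eta=(y\cdot\nabla\chi)(\cdot/R)$ and $\tilde\chi=\chi(\cdot/3R)$. Then
\begin{gather}
R|(D(\zeta g),i[D,\zeta]g)|+|(D(\zeta g),\eta g)|\lesssim\|D^{1/2}(\tilde\chi g)\|_2^2+R^{-1}\|g\|_2^2,\label{local}\\
\|[D,\zeta]g\|_{p+1}\lesssim R^{-1}\|g\|_{p+1}.\label{calderon}
\end{gather}
If $d\ge2$ and $g$ is radial, then
\begin{equation}\label{radial}
\|g\|^p_{L^{2p}(|x|\ge R)}\lesssim R^{-(d-1)/d}\|g\|_2\|D^{1/2}g\|_2^{p-1}.
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. The first bound in \eqref{mult} follows by interpolation between $L^2$ and $H^1$. It implies the second, because $(ig,\Lambda_\bh g)=\Im\int\bar g\,\bh\cdot\nabla g$. Estimate \eqref{calderon} is Calder\'on's commutator theorem \cite{Cal}.

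The operator $D-\langle D\rangle$ gains one derivative. So replacing $D$ by $\langle D\rangle$ changes the forms in \eqref{garding} and \eqref{local} by $\cO(\|g\|_2^2)$, and we may use the standard pseudodifferential calculus.

The symmetric matrix $\nabla\bw$ has eigenvalues $\chi^2(r)$ and, for $d\ge2$, $r^{-1}\int_0^r\chi^2\ge\chi^2(r)$. Up to order zero, the operator $[\langle D\rangle,\Lambda_\bw]-\chi\langle D\rangle\chi$ therefore has the nonnegative symbol
\[
\langle\xi\rangle^{-1}\big(\xi\cdot(\nabla\bw)\xi-\chi^2|\xi|^2\big).
\]
The sharp G\aa rding inequality \cite[Theorem 18.1.14]{Hor} gives \eqref{garding}.

The operators $\zeta\langle D\rangle[\langle D\rangle,\zeta]$ and $\zeta\langle D\rangle\eta$ have order one. Up to smoothing terms, their symbols are supported in $|y|\le2$. Each such operator $T$ thus differs from $\tilde\chi T\tilde\chi$ by a bounded operator on $L^2$. This gives \eqref{local}.

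For \eqref{radial}, let $g_K$ be the Littlewood--Paley piece of $g$ at dyadic frequency $K$. The Strauss inequality gives $|g_K(x)|^2\lesssim\|g_K\|_2\|\nabla g_K\|_2\lesssim K\|g_K\|_2^2$ for $|x|\ge1$. Hence
\[
\|g_K\|_{L^{2p}(|x|\ge1)}\lesssim K^{\frac{p-1}{2p}}\min\big\{\|g\|_2,\ K^{-1/2}\|D^{1/2}g\|_2\big\}.
\]
Summation over $K$ gives the claim.
\end{proof}

\end{document}
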